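\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\let\eps\varepsilon
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\ham}{ham}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}

\title{Resilience for tight Hamiltonicity at the threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Tight Hamilton cycles appear in the random $k$-uniform hypergraph $G^{(k)}(n,p)$, $k\ge3$, when $p$ has order $1/n$. We show that they are already resilient at this order. For every $\gamma>0$ there is a constant $C$ such that, if $p\ge C/n$, then asymptotically almost surely a tight Hamilton cycle remains however one deletes at most a $(\frac12-\gamma)$-proportion of the edges at each $(k-1)$-set. Allen, Parczyk and Pfenninger proved this for $p\ge n^{-1+\gamma}$. We also obtain an asymptotically optimal lower bound on the exponential growth rate of the number of surviving cycles.
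\end{abstract}
\maketitle

\section{Introduction}

By Dirac's theorem~\cite{Dirac}, a complete graph stays Hamiltonian when fewer than half of the edges at each vertex are deleted. Sudakov and Vu~\cite{SV} began the systematic study of such \emph{resilience} statements for the random graph $G(n,p)$. Lee and Sudakov~\cite{LS} proved a random analogue of Dirac's theorem for $p\ge C\log n/n$, which is the order of the Hamiltonicity threshold. Montgomery~\cite{Mon} and Nenadov, Steger and Truji\'c~\cite{NST} then showed that the random graph process is resilient from the moment it becomes Hamiltonian. Degrees are not concentrated at that moment, so they allow the deletion of a $(\frac12-\gamma)$-\emph{proportion} of the edges at each vertex.

A \emph{tight Hamilton cycle} in a $k$-uniform hypergraph, or \emph{$k$-graph}, is a cyclic ordering of the vertices in which any $k$ consecutive vertices form an edge. We write $\deg_G(x)$ for the number of edges of $G$ containing a set $x$. R\"odl, Ruci\'nski and Szemer\'edi~\cite{RRS} proved that such a cycle exists if $n$ is large and all $(k-1)$-sets have degree at least $(\frac12+\gamma)n$. In the binomial random $k$-graph $G^{(k)}(n,p)$ with $k\ge3$, the sharp threshold is $e/n$, by work of Dudek and Frieze~\cite{DF} and Narayanan and Schacht~\cite{NS}.

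The closest earlier result to ours is that of Allen, Parczyk and Pfenninger~\cite{APP}. For $p\ge n^{-1+\gamma}$ they showed that asymptotically almost surely (a.a.s.) every spanning subgraph of $G^{(k)}(n,p)$ whose $(k-1)$-sets all have degree at least $(\frac12+2\gamma)pn$ has a tight Hamilton cycle. They expected that $p$ could be reduced. They also pointed out that their hypothesis cannot be satisfied when $p=o(\log n/n)$, and suggested a proportional condition for that range. We prove the proportional statement down to the order of the threshold.

\begin{theorem}\label{thm:main}
For every $k\ge3$ and $\gamma>0$ there is $C$ such that, if $p\ge C/n$, then a.a.s.\ $\Gamma=G^{(k)}(n,p)$ has the following property. Every spanning subgraph $G$ of $\Gamma$ with $\deg_G(x)\ge(\frac12+\gamma)\deg_\Gamma(x)$ for all $(k-1)$-sets $x$ contains a tight Hamilton cycle.
\end{theorem}

We deduce this from a stronger theorem, which allows some $(k-1)$-sets to lose all their edges, and which counts the cycles. Call a spanning subgraph $G$ of $G^{(k)}(n,p)$ \emph{$(\alpha,\xi)$-Dirac} if every $(k-1)$-set has degree either $0$ or at least $\alpha pn$ in $G$, and every $(k-2)$-set lies in at most $\xi n$ of the $(k-1)$-sets of degree $0$.

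\begin{theorem}\label{thm:count}
For every $k\ge3$, $\alpha\in(\frac12,1)$ and $\eps\in(0,1)$ there are $\xi,C>0$ such that, if $p\ge C/n$, then a.a.s.\ every $(\alpha,\xi)$-Dirac subgraph of $G^{(k)}(n,p)$ contains at least $(1-\eps)^n(\alpha p)^n\,n!$ tight Hamilton cycles.
\end{theorem}

In both theorems the range of $p$ is optimal up to the value of $C$, which we do not determine. In Theorem~\ref{thm:count}, the constant $\frac12$ and the base $\alpha p$ of the count are optimal throughout the range; see the end of Section~\ref{sec:main}. The constant $\frac12$ in Theorem~\ref{thm:main} is optimal when $pn/\log n\to\infty$. For smaller $p$ the proportional condition also protects the edges at atypical sets, and we make no such claim for it there.

The case $p=1$ of Theorem~\ref{thm:count} contains the bound $(\alpha-o(1))^nn!$ of Joos and Xie~\cite{JX}. Tight Hamiltonicity for $p\gg1/n$ was known in random subgraphs of a fixed dense $k$-graph satisfying the condition of~\cite{RRS}, by Kelly, M\"uyesser and Pokrovskiy~\cite{KMP} and Joos, Lang and Sanhueza-Matamala~\cite{JLS}. In that setting the deletions are made before the random edges are seen. For resilience of other spanning structures in random hypergraphs, see~\cite{CEP} on Berge cycles, \cite{FH,FKw} on perfect matchings and~\cite{AKLMS} on loose cycles.

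\subsection{Ideas of the proof and outline}

When $pn$ is constant, a typical $(k-1)$-set has no neighbour in a given set of $o(n)$ vertices. This rules out connecting through such a set, and we use neither a reservoir nor absorbers. We compute a weighted count of the cycles directly.

First we construct a random tight walk in $G$ which visits all vertices equally often and has a spectral gap. Guiding a walk by a fractional matching of large entropy is an idea of Cuckler and Kahn~\cite{CK}; for hypergraph versions of their method see~\cite{GGJKO,JX,KSW}. If each visit to $v$ is marked by a variable $z_v$, then Hamilton cycles correspond to the coefficient of $\prod_vz_v$ in the trace of the $n$th power of the transition matrix.

Next we write this coefficient as an average of the trace over bounded random complex vectors $z$. The weak regularity lemma gives a partition of the vertices such that the spectrum depends mostly on the averages of $z$ over the parts. These boundedly many averages are treated by the saddle point method. Related asymptotic counts of permutations under spectral hypotheses were obtained by McCullagh~\cite{McC} and by Eberhard, Manners and Mrazovi\'c~\cite{EMM}.

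The remaining variables contribute a factor $\EE e^{H(Z)}$, where $H$ is holomorphic and has a small Hessian. The main point is that this oscillating average does not vanish. We prove this by showing that a Glauber-type dynamics on a polydisc contracts. Deducing non-vanishing from a complex Glauber dynamics is an idea of Liu, Wang, Yin and Yu~\cite{LWYY}, and Barvinok~\cite{Bar} gives non-vanishing criteria for similar averages. Our dynamics has complex states but genuine transition probabilities.

Section~\ref{sec:tools} collects the tools and Section~\ref{sec:main} deduces the theorems. The three steps above are carried out in Sections~\ref{sec:chain}, \ref{sec:cycle} and~\ref{sec:nonzero}. Two standard arguments are left to the appendix.

\section{Tools}\label{sec:tools}

\subsection{Notation}

Throughout, $k\ge3$ is fixed, $n$ is large, and
\[r=k-1,\qquad V=[n],\qquad d=pn,\qquad \Gamma=G^{(k)}(n,p).\]
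A \emph{neighbour} of an $r$-set is a vertex completing it to an edge. The \emph{link} of a $(k-2)$-set is the graph of pairs completing it to an edge. The \emph{halves} of $V$ are $[\lfloor n/2\rfloor]$ and its complement.

Inequalities between matrices, and their absolute values, are entrywise. We write $\|\cdot\|$ for the operator norm and $J$ for an all-ones matrix. For $z\in\CC^V$, let $|z|$ be the Euclidean norm, let $\|z\|_s=(n^{-1}\sum_v|z_v|^s)^{1/s}$, and let $\DD_a=\{z:\|z\|_\infty\le a\}$. Vectors are multiplied coordinatewise. A vector $w$ is \emph{unimodular} if all $|w_v|=1$, and then $\Var(w)=1-|n^{-1}\sum_vw_v|^2$. Given a partition of $V$ into \emph{clusters}, $\bar z$ is obtained by averaging $z$ over each cluster. We write $\partial_v$ for $\partial/\partial z_v$, $\nabla_a$ for the derivative along a vector $a$, and $\nabla^2$ for the Hessian.

\subsection{Properties of the random hypergraph}

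The first lemma discards the atypical $r$-sets.

\begin{lemma}\label{lem:core}
For $\xi\in(0,1)$ there is $C$ such that, if $d\ge C$, then a.a.s.\ there is a family $\cC$ of $r$-sets, called a \emph{core}, with the following properties.
\begin{enumerate}
\item[(C1)] Every $(k-2)$-set lies in at least $(1-\xi)n$ members of $\cC$.
\item[(C2)] Every $x\in\cC$ has $(1\pm\xi)d/2$ neighbours in $\Gamma$ in each half of $V$.
\item[(C3)] Every $x\in\cC$ lies in at most $\xi d$ edges of $\Gamma$ which have an $r$-subset outside $\cC$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call an $r$-set a \emph{seed} if it fails (C2). If $d\ge\log^2n$ then a.a.s.\ there are no seeds, so assume $d<\log^2n$. Then a.a.s.\ every set $U$ of at most $\log^3n$ vertices spans at most $2|U|$ edges, because $\sum_{1\le u\le\log^3n}n^u(u^kp)^{2u}=o(1)$. Call this event \emph{sparsity}.

Put $h=4k^2$, which we may assume is at most $\xi d/4$, and $j=\lceil\log n\rceil$. Declare the seeds \emph{bad}. While some other $r$-set $x$ lies in $h$ edges which each contain a bad set, choose one bad set in each of these edges as a \emph{parent} of $x$, and declare $x$ bad. The sets that never become bad form $\cC$. They satisfy (C2) and (C3).

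For a non-empty family $\cR$ of $r$-sets, a \emph{witness} is a family $\cW\supseteq\cR$ of $m\le j^2$ such sets, with union $U$, for which
\begin{enumerate}
\item[(i)] every member can be reached from $\cR$ by steps between members whose union is an edge;
\item[(ii)] at least $m/2$ members fail to have $(1\pm\xi/2)d/2$ neighbours outside $U$ in each half.
\end{enumerate}
Under sparsity, a family $\cR$ of bad sets together with all their ancestors is a witness, provided it has $m\le j^2$ members. Indeed, at most $2k|U|/h\le m/2$ members lie in $h$ or more edges inside $U$. The others are seeds, and they are counted in (ii).

The expected number of families of size $m$ satisfying (i) is at most $(2^{k+2}d)^m$. To see this, explore the family from $\cR$ using at most $m$ distinct edges. There are at most $4^m$ choices for the numbers of edges used at the successive members. Each edge has at most $n$ choices, is present with probability $p$, and has at most $2^k$ choices for the members it adds. For a fixed family, the events in (ii) are independent of each other and of (i), and each has probability at most $4e^{-\xi^2d/30}$. So the expected number of witnesses of size $m$ for $\cR$ is at most $\rho^m$, where $\rho=\xi e^{-2k}/4$, if $C$ is large.

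Hence a.a.s.\ no single $r$-set has a witness of size at least $j$. The first bad set with at least $j$ ancestors, counting itself, would have at most $hj$ of them. So a.a.s.\ all bad sets have fewer than $j$ ancestors, and every family of $j$ bad sets has a witness. For a $(k-2)$-set $S$, the expected number of families of $j$ supersets of $S$ which have a witness is at most $2\rho^j\binom nj$. If $S$ lies in $\xi n/2$ bad sets, there are at least $(\xi/4)^j\binom nj$ such families. By Markov's inequality the latter has probability at most $2n^{-2k}$. A union bound gives (C1).
\end{proof}

The next lemma is proved in the appendix.

\begin{lemma}\label{lem:link}
For $\xi>0$ there is $C$ such that, if $d\ge C$, then a.a.s.\ the following holds for the link in $\Gamma$ of every $(k-2)$-set. If $A$ is the adjacency matrix of a subgraph induced by vertices of degree at most $2d$ in the link, then $\|A-pJ\|\le\xi d$.
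\end{lemma}

Let $\Gamma'$ consist of the edges of $\Gamma$ all of whose $r$-subsets have degree at most $2d$. A \emph{walk with $\ell$ edges} is a sequence $v_0,\dots,v_t$, where $t=\ell+r-1$, in which any $k$ consecutive terms form an edge and any two terms at distance at most $k$ are distinct. In particular, different overlapping blocks of $k$ positions carry different edges.

\begin{lemma}\label{lem:walk}
There is $K_0=K_0(k)$ such that, if $d\ge1$, then a.a.s.\ the following hold for all $1\le\ell\le\log n$. Among the walks with $\ell$ edges in $\Gamma'$,
\begin{enumerate}
\item[(a)] at most $(K_0d)^\ell n^r(|A||A'|/n^2)^{0.999}$ have $v_0\in A$ and $v_t\in A'$, for all $A,A'\subseteq V$;
\item[(b)] at most $(3d)^\ell n^{r-7/4}$ have $v_i=v$ and $v_j=v_l$, for all $v\in V$ and distinct $i,j,l$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $Y=(3d)^\ell n^{r-2}$. We estimate moments by adding one walk at a time. Let $O$ be the union of the walks chosen so far; it has $n^{o(1)}$ vertices. We sum the \emph{weight} $p^{e(W\setminus O)}$ over walks $W$ of the complete $k$-graph for which all $r$-sets have degree at most $2d$ in $O\cup W$.

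Start at a position with a prescribed vertex. Expose the other $r-1$ positions of a block of $r$ positions containing it, and call these \emph{initial}. Then extend the exposed interval one position at a time. An initial position contributes a factor at most $n$ to the total weight. A later one contributes at most $2d+np=3d$, as it completes either an existing edge or a new one. Call a position \emph{free} if it is initial or completes a new edge. Call its vertex \emph{fresh} if that vertex is not prescribed, not in $O$ and not exposed earlier. A \emph{coincidence} is a free position whose vertex is not fresh. Requiring one or two coincidences improves the bound $nY$ on the total weight by a factor $n^{-1+o(1)}$ or $n^{-2+o(1)}$ respectively.

For (b), start at $v_i=v$. As long as all other exposed vertices are fresh, the next position is free. Indeed, an edge it completes is not in $O$, and could only repeat the adjacent edge of $W$, which is forbidden. So $v_j=v_l$ forces a coincidence, and the total weight is at most $n^{o(1)}Y$. The eighth moment of the number of such walks is therefore at most $n^{o(1)}Y^8$. This number exceeds $n^{1/4}Y$ with probability at most $n^{-2+o(1)}$, which suffices for a union bound.

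For (a), prescribe $v_0=a$ and $v_t=b$, and start at $v_0$. Walks in which position $t$ is free have total weight at most $n^{r-1}(3d)^{\ell-1}p\le Y$. Walks with two coincidences have total weight $o(Y)$. Since $k\ge3$, the two positions following a fresh vertex are free, if they exist. By considering the last fresh vertex, we see that the remaining walks have no fresh vertex. In such a walk position $1$ is a coincidence, so position $r$ is not free and the first edge lies in $O$. This leaves at most $k\deg_O(a)$ choices for $v_1$. The total weight is thus at most $(2+k\deg_O(a))Y$.

Let $Y_{ab}$ count the walks from $a$ to $b$ in $\Gamma'$, and put $m=1000$ and $s=\lceil\log n\rceil$. Expand $(n^{-2}\sum_{a,b}Y_{ab}^m)^s$ into $s$ groups, each consisting of a uniformly random pair $(a,b)$ and $m$ walks. If $a$ avoids the earlier groups, then $\deg_O(a)\le m\ell$ throughout its group. The contrary has probability $n^{-1+o(1)}$ and costs a factor $n^{o(1)}$. The expectation is therefore at most $\big(2(2+km\ell)^mY^m\big)^s$. So with probability at least $1-2^{-s}$ we have $n^{-2}\sum Y_{ab}^m\le4(2+km\ell)^mY^m$. H\"older's inequality gives (a).
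\end{proof}

\subsection{Dense models and weak regularity}

The following operator-norm version of the dense model theorem is proved in the appendix, by the duality argument of~\cite{Gow,RTTV}.

\begin{lemma}\label{lem:dense}
For $\sigma>0$ there is $\xi>0$ such that the following holds. If $0\le W\le A$ are square matrices of order at most $n$ and $\|A-pJ\|\le\xi d$, then $\|W-pU\|\le\sigma d$ for some matrix $0\le U\le J$.
\end{lemma}

\begin{lemma}[Frieze and Kannan~\cite{FK}]\label{lem:FK}
For $m\in\mathbb N$ and $\sigma>0$ there is $q$ such that, for any $\phi_1,\dots,\phi_m\colon V^k\to[-1,1]$, some equipartition of $V$ into between $2$ and $q$ clusters satisfies
\[\Big|n^{-k}\sum_{e\in V^k}\phi_i(e)\Big(\prod_jz_{e_j}-\prod_j\bar z_{e_j}\Big)\Big|\le\sigma\qquad\text{for all $i$ and all $z\in\DD_1$.}\]
\end{lemma}

In its usual form this result approximates each $\phi_i$ in cut norm by a combination, with bounded coefficients, of boundedly many indicators of boxes. To obtain the form above, take an equipartition in which all but a small proportion of the clusters are split by no side of any box.

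\subsection{Chain lemma}

Let $\Omega\subseteq V^k$ carry a probability measure $\mu$ of full support. Matrices indexed by $\Omega$ act on $L^2(\mu)$, and their norms are taken there. Put $\Pi(e,f)=\mu(f)$. A \emph{shift matrix} is a matrix $M\ge0$ with $M(e,f)=0$ unless $f_i=e_{i+1}$ for all $i<k$. For $z\in\CC^V$ define
\[M_z(e,f)=M(e,f)z_{f_k},\qquad B=M^k,\qquad D_z=\diag(z_{e_1}\cdots z_{e_k}),\qquad T_z=M_z^k=BD_z.\]
The polynomial $F(z)=\tr M_z^n$ is homogeneous of degree $n$. Let $\ham(M)$ be its coefficient of $\prod_vz_v$. If $\Omega$ consists of ordered edges of $G$, then $\ham(M)$ is a sum over tight Hamilton cycles of $G$ with a starting point and a direction. Each is weighted by the product of the $n$ entries of $M$ along it.

\begin{definition}
A shift matrix $M$ is \emph{$(\delta,q)$-regular} if some equipartition of $V$ into between $2$ and $q$ clusters satisfies $\|B(D_z-D_{\bar z})B\|\le\delta$ for all $z\in\DD_1$.

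It is \emph{$(K,\delta)$-good} if it is stochastic with stationary distribution $\mu$ and the following hold. Here $(X_t)$ is the sequence of vertices for which $(X_{t+1},\dots,X_{t+k})$ is the stationary chain.
\begin{enumerate}
\item[(M1)] $X_0$ is uniform on $V$.
\item[(M2)] $\|B^3-\Pi\|\le1-1/K$, and $\|T_w^3\|\le1-\Var(w)/K$ for all unimodular $w$.
\item[(M3)] $B=B_0+E$, where $|B_0|\le K\Pi$ and $\|E\|\le\delta$.
\item[(M4)] For $1\le t\le\log n$, all $A,A'\subseteq V$, all $v\in V$ and all distinct $i,j,l\in\{0,\dots,t\}$,
\[\PP(X_0\in A,\,X_t\in A')\le K^t\big(|A||A'|/n^2\big)^{0.999},\qquad\PP(X_i=v,\,X_j=X_l)\le K^tn^{-7/4}.\]
\end{enumerate}
\end{definition}

\begin{lemma}[Chain Lemma]\label{lem:chain}
For $\alpha\in(\frac12,1)$ and $\eps>0$ there is $K\ge2$ such that for every $\delta>0$ there are $q,\xi,C$ with the following property. If $d\ge C$, then a.a.s.\ every $(\alpha,\xi)$-Dirac $G\subseteq\Gamma$ has a $(K,\delta)$-good shift matrix $M$ on a set $\Omega$ of its ordered edges, and a function $\varphi\colon\Omega\to[-K,K]$ with $\EE_\mu\varphi=0$, such that
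\begin{enumerate}
\item[(a)] $M(e,f)\le\exp(\varphi(f)+\eps)/(\alpha d)$ for all $e,f\in\Omega$;
\item[(b)] $M^{(s)}=M\diag(\exp(s\varphi))$ is $(\delta,q)$-regular for each $s\in[0,1]$.
\end{enumerate}
\end{lemma}

\subsection{Cycle lemma}

The next lemma is deterministic.

\begin{lemma}[Cycle Lemma]\label{lem:cycle}
For $K\ge2$ and $s>0$ there is $\delta>0$ such that the following hold for every fixed $q$, all large $n$ and every $(\delta,q)$-regular shift matrix $M$.
\begin{enumerate}
\item[(a)] If $\|M^j\|\le K$ for all $j\ge0$, then $\ham(M)\le e^{-n+sn}$.
\item[(b)] If $M$ is $(K,\delta)$-good, then $\ham(M)\ge e^{-n-o(n)}$.
\end{enumerate}
\end{lemma}

\subsection{Non-vanishing lemma}

Let $Z\in\CC^V$ have independent coordinates, each distributed as $2e^{i\vartheta}$, where $\vartheta$ has density $(1+\cos\vartheta)/(2\pi)$ on $(-\pi,\pi)$. Then $\EE Z_v=1$, and $\EE Z_v^j=0$ for $j\ge2$. So for $f$ holomorphic near $\DD_2$,
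\begin{equation}\label{eq:Z}
\EE f(Z)\text{ is the sum of the coefficients of the squarefree monomials of }f.
\end{equation}

\begin{lemma}[Non-vanishing Lemma]\label{lem:nonzero}
There is an absolute constant $\delta_0>0$ such that the following holds for large $n$. Let $H$ be holomorphic near $\DD_6$ with $H(\one)=0$. Suppose that on $\DD_6$, for all $u,v\in V$,
\[\|\nabla^2H\|\le\delta_0,\qquad|\partial_u\partial_vH|\le n^{-0.995},\qquad\sum_{u'\in V}\sup_{\DD_6}|\partial_{u'}^2\partial_vH|\le n^{-1/2}.\]
Put $g=\nabla H(\one)$ and $N=n^{0.01}+|g|^2$. Then $|\EE e^{H(Z)}|\le e^{O(N)}$. If moreover $|g|^2\le\sqrt n$ and $\|g\|_\infty\le\frac1{20}$, then $|\EE e^{H(Z)}|\ge e^{-O(N)}$. The implied constants are absolute.
\end{lemma}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:count}}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Take $K$ from Lemma~\ref{lem:chain} with input $\alpha$ and $\eps/3$. Implied constants in this proof depend only on $k$ and $K$. Choose $s>0$ small in terms of $k,K,\eps$, then choose $\delta$ small, and take $q,\xi,C$ from that lemma. Given $G$, we obtain $M$ and $\varphi$. By Lemma~\ref{lem:cycle}(b), $\ham(M)\ge e^{-n-o(n)}$.

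By (M2), $\|M^j-\Pi\|$ decays geometrically at a rate depending only on $k$ and $K$. Analytic perturbation of the simple eigenvalue $1$ shows that $M^{(s)}$ has a leading eigenvalue $\lambda=1+s\EE_\mu\varphi+O(s^2)=1+O(s^2)$, and that $\|(M^{(s)})^j\|=O(\lambda^j)$. Apply Lemma~\ref{lem:cycle}(a) to the $(2\delta,q)$-regular matrix $M^{(s)}/\lambda$, with $s^2$ in place of $s$. This gives $\ham(M^{(s)})\le e^{-n+O(s^2n)}$.

It follows that the cycles along which $\varphi$ sums to more than $\eps n/3$ contribute at most $e^{-n-\eps sn/3+O(s^2n)}\le\frac12\ham(M)$ to $\ham(M)$. Every other cycle has weight at most $e^{2\eps n/3}(\alpha d)^{-n}$. Each tight Hamilton cycle has $2n$ choices of starting point and direction. So the number of these cycles is at least
\[e^{-n-2\eps n/3-o(n)}(\alpha d)^n\ge(1-\eps)^n(\alpha p)^n\,n!\,.\qedhere\]
\end{proof}

To \emph{restrict} a subgraph of $\Gamma$ to a core $\cC$ is to keep the edges all of whose $r$-subsets lie in $\cC$.

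\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $\gamma<\frac12$. Put $\alpha=\frac12+\frac\gamma2$. Take $\xi\le\gamma/4$ small enough for Theorem~\ref{thm:count} with $\eps=\frac12$, and take a core $\cC$ with this $\xi$. In the restriction of $G$ to $\cC$, every member of $\cC$ has degree at least $((\frac12+\gamma)(1-\xi)-\xi)d\ge\alpha d$, and all other $r$-sets have degree $0$. By (C1) this restriction is $(\alpha,\xi)$-Dirac, so Theorem~\ref{thm:count} applies.
\end{proof}

We now justify the optimality claims, for any small $\xi$ and any $d$ large in terms of $\xi$. As in the construction of Katona and Kierstead~\cite{KK}, delete from $\Gamma$ the edges with exactly $\lfloor k/2\rfloor$ vertices in the first half of $V$. Along a tight Hamilton cycle, the number of vertices an edge has in that half changes by at most one per step and averages $k/2+o(1)$. So it takes the value $\lfloor k/2\rfloor$, and no such cycle survives. Every $r$-set keeps all its neighbours in one of the halves, so the restriction to a core is $(\frac12-2\xi,\xi)$-Dirac. If $d/\log n\to\infty$, then without restricting, a.a.s.\ every $r$-set keeps a $(\frac12-o(1))$-proportion of its edges.

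For the count, keep each edge of $\Gamma$ independently with probability $\alpha'=\alpha/(1-2\xi)$, and restrict the resulting random $k$-graph to its own core. The result is a.a.s.\ $(\alpha,\xi)$-Dirac, and by Markov's inequality it a.a.s.\ has at most $(\alpha'p)^nn!$ tight Hamilton cycles.

\section{Proof of the Chain Lemma}\label{sec:chain}

Put $\gamma=\alpha-\frac12$. Choose $\rho$ small in terms of $k,\gamma,\eps$. Then choose $\sigma$ small in terms of these constants and $\delta$, then $\xi$ small, and finally $C$ large. In Section~\ref{sec:weights} the implied constants depend only on $k$ and $\gamma$. In the rest of this section they may also depend on $\rho$, and $K$ is chosen large in terms of them. Thus $K$ does not depend on $\delta$.

Assume the conclusions of Lemmas~\ref{lem:core}--\ref{lem:walk}. Let $G'$ be the restriction of $G$ to a core, so $G'\subseteq\Gamma'$. Let $\cC$ now denote the members of that core with positive degree in $G$. They have degree between $(\alpha-\xi)d$ and $2d$ in $G'$, and all other $r$-sets have degree $0$ in $G'$.

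For a $(k-2)$-set $S$ put $N_S=\{a:S\cup\{a\}\in\cC\}$, so $|N_S|\ge(1-2\xi)n$. Let $A_S$ be the adjacency matrix, on $N_S$, of the link of $S$ in $G'$. By Lemma~\ref{lem:link}, for $X,Y\subseteq N_S$,
\begin{equation}\label{eq:mix}
e_S(X,Y):=\one_X^TA_S\one_Y\le p|X||Y|+\xi d\sqrt{|X||Y|}.
\end{equation}
Also, Lemma~\ref{lem:dense} applies with accuracy $\sigma^2$ to every matrix between $0$ and $A_S$.

\subsection{Weights}\label{sec:weights}

There are weights $\omega(x)=1+O(\xi)$, for $x\in\cC$, such that $\sum_{x\ni v}\omega(x)=\binom{n-1}{r-1}$ for every $v$. To find them, put $\omega(x)=1+\sum_{u\in x}y_u$. After division by $\binom{n-1}{r-1}$, the requirement becomes a linear system for $y$ whose right-hand side has entries $O(\xi)$. Its matrix is within $O(\xi)$ of $I+(r-1)J/n$ as an operator on $\ell_\infty$. The latter matrix has an inverse of norm at most $2$ on $\ell_\infty$. So there is a solution with $\|y\|_\infty=O(\xi)$.

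\begin{claim}\label{cl:W}
For each $S$ there is a matrix $W_S$ on $N_S$ such that
\begin{enumerate}
\item[(i)] row $a$ and column $a$ both sum to $\omega(S\cup\{a\})$, for every $a\in N_S$;
\item[(ii)] $\frac{\gamma\rho}{100d}A_S\le W_S\le O(1/d)A_S$;
\item[(iii)] $\sum_{a,b}W_S(a,b)\log(\alpha dW_S(a,b))\le O(\sqrt\rho\,n)$.
\end{enumerate}
\end{claim}

\begin{proof}
Drop the subscript $S$ and put $m=|N|$. A \emph{line} is a row or a column. Take $0\le U\le J$ with $\|A-pU\|\le\sigma^2d$. The line sums of $U$ fall short of $\alpha m$ by $O(\sigma^2n^2)$ in total. Increasing entries by this much in total, we may assume that they lie in $(0,1]$ and that all line sums are at least $\alpha m$. The change has Frobenius norm $O(\sigma n)$, so now $\|A-pU\|=O(\sigma d)$.

By Sinkhorn's theorem there are positive vectors $s,t$, with $\max s=\max t$, such that $(s_aU_{ab}t_b/m)$ is doubly stochastic. Let $s^*$ and $t^*$ be their $\lceil(1+\gamma)m/2\rceil$-th smallest entries. The rectangle $\{s_a\le s^*\}\times\{t_b\le t^*\}$ has mass at least $\gamma m$, so $s^*t^*\ge\gamma$. The line sums give $s_at^*\le2/\gamma$ and $s^*t_b\le2/\gamma$. Hence $s_at_b\le4/\gamma^3$ for all $a,b$. They also give $s_a\max t\ge1$ and $t_b\max s\ge1$. So all entries of $s$ and $t$ are $\Theta(1)$.

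Let $a$ maximise $s_a$, and let $L$ be the average of $\log t_b$ with weights $U_{ab}$. Jensen's inequality in row $a$ gives $\log\max s+L\le-\log\alpha$. These weights are at most $1$ and sum to at least $m/2$, so
\[\frac1m\sum_b\log t_b\le\tfrac12(L+\log\max t)\le-\tfrac12\log\alpha.\]
The same holds for $s$. The line sums of $W'=(s_aA_{ab}t_b/d)$ differ from $1$ by $O(\sigma n)$ in total. Therefore
\begin{equation}\label{eq:ent}
\sum_{a,b}W'_{ab}\log(\alpha dW'_{ab})=\sum_{a,b}W'_{ab}(\log\alpha+\log s_a+\log t_b)\le O(\sigma n).
\end{equation}

We now correct the line sums. Put $c=\gamma/100$. Scale down to sum $1$ the rows of $W'$ whose sums exceed $1$, and then do the same for the columns. Multiply by $1-\rho$ and add $c\rho A/d$. Compared with (i), the resulting matrix has row deficits $\omega_1(a)$ and column deficits $\omega_2(b)$ in $[(1-3c)\rho,2]$, with a common total $\Delta\le(1+c)\rho m$. By the max-flow min-cut theorem, these deficits are the line sums of a matrix between $0$ and $\frac8{\gamma d}A$, provided that
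\[\frac8{\gamma d}\,e(X,Y)\ge\omega_1(X)+\omega_2(Y)-\Delta\qquad\text{for all }X,Y\subseteq N.\]
Suppose that the right-hand side is positive and, by symmetry, that $|X|\le|Y|$. From $\omega_1(N\setminus X)+\omega_2(N\setminus Y)<\Delta$ we get $|N\setminus Y|\le(\frac12+3c)n$. From $\omega_2(N\setminus Y)<\omega_1(X)$ we get $|N\setminus Y|\le4|X|/\rho$. Applying~\eqref{eq:mix} to $X$ and $N\setminus Y$ gives
\[e(X,Y)\ge\big(\alpha-\xi-\tfrac12-3c-2\xi\rho^{-1/2}\big)d|X|\ge\gamma d|X|/4.\]
This suffices, as $\omega_1(X)\le2|X|$.

Adding this last matrix gives $W$ satisfying (i) and (ii), with $\sum|W_{ab}-W'_{ab}|=O(\rho n)$. There are at most $2dn$ non-zero entries, and $x\log(\alpha x)$ is $\frac12$-H\"older on bounded intervals. So (iii) follows from~\eqref{eq:ent} by Cauchy--Schwarz.
\end{proof}

\subsection{The chain}

Let $\Omega$ be the set of orderings of edges of $G'$, and $\Sigma$ the set of orderings of members of $\cC$. For $e=(a,S,b)\in\Omega$, where $S$ is now ordered, put $W(e)=W_S(a,b)$. Let $\mu$ be proportional to $W$. By Claim~\ref{cl:W}(i), the first $r$ entries and the last $r$ entries of a $\mu$-random edge have the same distribution $\mu'$ on $\Sigma$, which is proportional to $\omega$. We have $\mu'(x)=\Theta(n^{-r})$ and $\mu(e)=\Theta(n^{-r}/d)$.

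Fix $x\in\Sigma$. Then $w^-(a)=W(a,x)/\omega(x)$ and $w^+(b)=W(x,b)/\omega(x)$ are probability distributions on the neighbours of $x$ in $G'$, with values $\Theta(1/d)$. We modify their independent coupling so that $a\ne b$ always. Cut a circle into arcs of lengths $w^-(a)w^+(a)$, one for each neighbour $a$. Choose a uniform point, and rotate it by a uniform amount between a quarter and three quarters of a turn. Redistribute the mass of the event $a=b$ according to the pair of arcs containing the point and its image. This gives a coupling $Q_x$ of $w^-$ and $w^+$ with
\[Q_x(a,a)=0,\qquad Q_x(a,b)=(1+O(1/d))\,w^-(a)w^+(b)\quad(a\ne b).\]
Define $M\big((a,x),(x,b)\big)=Q_x(a,b)/w^-(a)$. This is a stochastic shift matrix with stationary distribution $\mu$. The choice of $\omega$ gives (M1).

The sequence $(X_t)$ follows walks of $\Gamma'$, and a given walk with $\ell$ edges has probability at most $n^{-r}O(1/d)^\ell$. So Lemma~\ref{lem:walk} gives (M4) for $t\ge r$. For $t<r$ it holds because $X_0,\dots,X_{r-1}$ are distinct and have distribution $\mu'$.

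Let $\varphi$ be $\log(\alpha dW)$ minus its $\mu$-mean. By Claim~\ref{cl:W}, $\varphi=O(1)$ and this mean is at most $\eps/2$. Since $M(e,f)\le(1+O(\xi))W(f)$, part (a) of the lemma follows.

Let $I_1,I_2\colon L^2(\mu')\to L^2(\mu)$ be the isometries which evaluate a function on the first and on the last $r$ entries of an edge. The independent couplings would give the matrix $I_2I_1^*$. By Schur's test, $E'=M-I_2I_1^*$ has norm $O(1/d)$. Since $Q_x$ has the right marginals, $E'I_1=0$ and $I_2^*E'=0$. Hence for all $f$,
\begin{equation}\label{eq:pyth}
\|Mf\|^2=\|I_1^*f\|^2+\|E'f\|^2\qquad\text{and}\qquad\|E'f\|\le\tfrac12\|f-I_1I_1^*f\|.
\end{equation}

\subsection{The spectral gap}

Consider the bipartite graph with biadjacency matrix $A_S$. Let $X$ and $Y$ be subsets of its two sides with $|X|+|Y|\le|N_S|$. By~\eqref{eq:mix}, the number of edges leaving $X\cup Y$ is at least
\[(\alpha-\xi)d(|X|+|Y|)-2e_S(X,Y)\ge\tfrac12\gamma d(|X|+|Y|).\]
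The degrees are at most $2d$, so by Cheeger's inequality the Laplacian has spectral gap $\Omega(d)$. Thus for all $f,g\colon N_S\to\CC$,
\begin{equation}\label{eq:poin}
\frac1n\sum_{a,b\in N_S}|f(a)-g(b)|^2\le O(1/d)\sum_{a,b\in N_S}A_S(a,b)|f(a)-g(b)|^2.
\end{equation}

Let $w$ be unimodular, and write $(wf)(e)=w_{e_k}f(e)$. Given a unit vector $f_0$, put $f_{j+1}=M(wf_j)$, $g_j=I_1^*(wf_j)$ and $\theta^2=1-\|f_{3k}\|^2$. Note that $f_{3k}=T_w^3f_0$. By~\eqref{eq:pyth}, both $\|wf_j-I_1g_j\|$ and $\|f_{j+1}-I_2g_j\|$ are $O(\theta)$ for $j<3k$. Hence $\|g_0\|^2\ge1-O(\theta^2)$, and $\|I_1g_{j+1}-wI_2g_j\|=O(\theta)$ for $j\le3r$. Summing~\eqref{eq:poin} over ordered $S$ gives
\[n^{-k}\sum_S\sum_{a,b\in N_S}|g_{j+1}(a,S)-w_bg_j(S,b)|^2=O(\theta^2).\]

Take a uniformly random sequence $(x,y,v,y',x')$ with $x,y,y',x'\in V^r$ and $v\in V$. Call it \emph{admissible} if all its $3r+2$ blocks of $r$ consecutive terms lie in $\Sigma$. Write $w(y)=\prod_iw_{y_i}$. Using the last estimate $3r+1$ times, we get
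\[\EE\Big[\one_{\text{admissible}}\,\big|g_{3r+1}(x)-w(y)w_vw(y')w(x')g_0(x')\big|^2\Big]=O(\theta^2).\]
Fix $x,x'\in\Sigma$ and $v\in V$. Every other block contains a random vertex, and takes its fixed vertices from at most one of $x,v,x'$. Since $|N_S|\ge(1-2\xi)n$ for all $S$, the sequence is admissible with probability $1-O(\xi)$.

For any $v,v'$, therefore, most choices of $y,y'$ are admissible with both. Comparing the two sequences gives $\EE|w_v-w_{v'}|^2\,\|g_0\|^2=O(\theta^2)$, so $\Var(w)=O(\theta^2)$. If $w=\one$ and $f_0$ has mean zero, then so does $g_0$, and
\[\|g_0\|^2\le\EE_{x,x'\sim\mu'}|g_{3r+1}(x)-g_0(x')|^2=O(\theta^2).\]
So in this case $\theta=\Omega(1)$. These two conclusions prove (M2).

\subsection{Regularity}

Fix $s\in[0,1]$, and put $\Phi=\diag(\exp(s\varphi))$ and $P=I_1^*\Phi I_2$. Then $B^{(s)}=(M\Phi)^k$ is within $O(1/d)$ of $I_2P^rI_1^*\Phi$ in norm.

The matrix $P$ has one block for each ordered $S$, with rows $(a,S)$ and columns $(S,b)$, and this block is at most $O(1/d)A_S$. Different blocks share no row or column. Applying Lemma~\ref{lem:dense} to each block gives a matrix $\tilde P$ with the same blocks and with entries $O(1/n)$, such that $\|P-\tilde P\|=O(\sigma)$. There is at most one sequence of $r$ shifts from one $r$-tuple to another, so $\tilde P^r$ has entries $O(n^{-r})$. For $s=0$, the matrix $B_0=I_2\tilde P^rI_1^*$ proves (M3).

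As an operator on $L^2(\mu')$, $\tilde P^r$ has a bounded kernel. So it has $O(\sigma^{-2})$ singular values exceeding $\sigma$, and their left and right unit singular functions $f_i,g_i$ are bounded by $O(1/\sigma)$. Let $L$ be this part of the singular value decomposition, so $\|\tilde P^r-L\|\le\sigma$.

For $z\in\DD_1$, the matrix $I_1^*\Phi D_zI_2$ is obtained from $P$ by multiplying row $x$ by $z_{x_1}$ and column $x'$ by $\prod_iz_{x'_i}$. Let $\tilde P_z$ be obtained from $\tilde P$ in the same way. Then
\[\|B^{(s)}(D_z-D_{\bar z})B^{(s)}\|=O\big(\sigma+\|L(\tilde P_z-\tilde P_{\bar z})L\|\big).\]
Each of the $O(\sigma^{-4})$ numbers $\langle g_i,\tilde P_zf_j\rangle$ has the form $n^{-k}\sum_{e\in V^k}\phi(e)\prod_lz_{e_l}$, where $\phi=O(\sigma^{-2})$ does not depend on $z$. Lemma~\ref{lem:FK} gives an equipartition into boundedly many clusters for which each of them changes by at most $\sigma^5$ when $z$ is replaced by $\bar z$. The last display is then $O(\sigma)$, which is at most $\delta$. This proves (b) and completes the proof of Lemma~\ref{lem:chain}.\qed

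\section{Proof of the Cycle Lemma}\label{sec:cycle}

Fix a partition witnessing regularity. We may assume it has exactly $q$ clusters, of sizes $n_1,\dots,n_q$. By homogeneity, $\|B(D_z-D_{\bar z})B\|\le200^k\delta$ on $\DD_{200}$. Write $R_z=(\zeta-T_z)^{-1}$. Implied constants depend only on $k$ and $K$, unless a subscript shows otherwise.

\subsection{Perturbing the resolvent}

The matrices $T_z$ and $T_{\bar z}$ need not be close in norm. The following device, familiar from the theory of collectively compact operators~\cite{Ans}, compares them nevertheless.

\begin{lemma}\label{lem:pert}
Let $z,z'\in\DD_{200}$ and $|\zeta|\ge\frac12$, and suppose $\|B\|,\|R_{z'}\|\le L$. If $\beta=\|B(D_z-D_{z'})B\|$ is small enough in terms of $k$ and $L$, then $R_z$ exists, $\|R_z\|=O_L(1)$ and $\|(R_z-R_{z'})B\|=O_L(\beta)$.
\end{lemma}

\begin{proof}
Put $X=B(D_z-D_{z'})R_{z'}$. Since $R_{z'}B=\zeta^{-1}B(I+D_{z'}R_{z'}B)$, we have $\|XB\|=O_L(\beta)$, and hence $\|X^2\|=O_L(\beta)$. So $I-X$ has the bounded inverse $(I+X)(I-X^2)^{-1}$. Now use $\zeta-T_z=(I-X)(\zeta-T_{z'})$ and $R_z-R_{z'}=R_zX$.
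\end{proof}

\subsection{An integral formula}

Consider first a single cluster of size $m$, and a polynomial $f$ in its variables which is homogeneous of degree $m$. Identify $\bar z$ with the average of these variables, and write $f(z)=\sum_j\bar z^{\,m-j}f_j(z-\bar z)$, where $f_j(u)$ is the part of $f(\one+u)$ of degree $j$. By~\eqref{eq:Z}, the coefficient of $\prod z_v$ in $f$ is
\[\sum_{j=0}^m\frac{(m-j)!}{m^{m-j}}\,\EE f_j(Z-\bar Z)=\frac{m!}{m^m}\int\EE f\big(\one+y(Z-\bar Z)\big)\,d\nu_m(y),\]
for any complex measure $\nu_m$ with moments $\int y^j\,d\nu_m=m^j(m-j)!/m!$ for $0\le j\le m$.

These are the moments of $Y=m/Y'$, where $Y'$ is a sum of $m+1$ independent standard exponential variables. We have $\PP(Y>2)\le e^{-m/10}$ and $\EE Y^m\le e^m$. H\"older's inequality gives $t_j:=\EE[Y^j\one_{Y>2}]\le4^je^{-m/10}$ for $j\le m$. Let $\nu_m$ be the law of $Y$ restricted to $(0,2]$, plus the measure with density $\sum_{j=0}^mt_jy^{-j}$ with respect to the uniform probability measure on the circle $|y|=8$. This has the required moments, and its part on the circle has total variation at most $2e^{-m/10}$.

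From now on $w$ and $y$ are vectors which are constant on clusters. Let $\nu=\prod_c\nu_{n_c}$, and let $dw$ be the uniform probability measure on the unimodular $w$. Integration over $w$ picks out the monomials with degree $n_c$ in each cluster $c$. Applying the formula above in each cluster, we get
\begin{equation}\label{eq:int}
\ham(M)=\prod_c\frac{n_c!}{n_c^{n_c}}\iint\Theta(w,y)\,dw\,d\nu(y),\qquad\Theta(w,y)=\frac{\EE F\big(w+wy(Z-\bar Z)\big)}{\prod_vw_v}.
\end{equation}
The product in front is $e^{-n+o(n)}$. On the set of real $y$ with $\|y-\one\|_\infty\le n^{-0.4}$, the measure $\nu$ is positive and has mass $1-o(1)$. Outside this set its total variation is at most $\exp(-\Omega_q(n^{0.2}))$. The argument of $F$ lies in $\DD_{200}$, and its vector of cluster averages is $w$.

\begin{proof}[Proof of Lemma~\ref{lem:cycle}(a)]
For unimodular $w$ we have $|T_w^j|\le B^j$, so $\|R_w\|\le K/s$ when $|\zeta|\ge1+s$. By Lemma~\ref{lem:pert}, $T_z$ has spectral radius at most $1+s$ whenever $z\in\DD_{200}$ and $\bar z=w$. Hence $|F(z)|\le n^k(1+s)^{n/k}$, and~\eqref{eq:int} gives the result.
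\end{proof}

\subsection{The leading eigenvalue}

Now let $M$ be $(K,\delta)$-good. Choose $\eta>0$ small in terms of $k$ and $K$, and let $\delta$ be much smaller. Define the convex sets
\[\cU=\{z:\|z\|_\infty<200,\ \|\bar z-\one\|_2<\eta\},\qquad\cU'=\{z:\|z\|_\infty<199,\ \|\bar z-\one\|_2<\eta/2\}.\]

\begin{lemma}\label{lem:eig}
There is a holomorphic function $\Psi=O(n)$ on $\cU$ with the following properties.
\begin{enumerate}
\item[(i)] $|F-e^\Psi|\le e^{-\Omega(n)}$, $\Psi(\one)=0$ and $\nabla\Psi(\one)=\one$. For unimodular $w\in\cU$ we have $\re\Psi(w)\le-n\Var(w)/(3kK)$.
\item[(ii)] $|\partial_u\partial_v\Psi|=O(n^{-0.996})$ for all $u,v$, and $\sum_u\sup_{\cU}|\partial_u^2\partial_v\Psi|=O(n^{-2/3})$ for all $v$.
\item[(iii)] On $\cU'$ we have $|\nabla_{a-\bar a}\nabla_b\Psi|=O(\delta^{1/7}|a||b|)$ for all $a,b\in\CC^V$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $\kappa=1/(10K)$. By (M2), $\|R_{\one}\|=O(1)$ on the set where $|\zeta|\ge1-2\kappa$ and $|\zeta-1|\ge\kappa$. For $z\in\cU$, (M1) and (M3) give $|B_0(D_{\bar z}-I)B_0|\le O(\eta)\Pi$. With regularity this yields $\|B(D_z-I)B\|=O(\eta)$. By Lemma~\ref{lem:pert}, $\|R_z\|=O(1)$ on the same set of $\zeta$. By continuity, $T_z$ has exactly one eigenvalue $\lambda(z)$ within $\kappa$ of $1$, counted with multiplicity, and all others have modulus below $1-2\kappa$.

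Put $\Psi=\frac nk\log\lambda$. The eigenvalue of $M_z$ of largest modulus is a continuous $k$th root of $\lambda(z)$ which equals $1$ at $\one$. So its $n$th power is $e^\Psi$, and $|F-e^\Psi|\le n^k(1-2\kappa)^{n/k}$. By (M1), $\partial_v\lambda(\one)=\langle1,B(\partial_vD_z)1\rangle|_{z=\one}=k/n$. The bound on $\re\Psi(w)$ follows from (M2).

For later use, define
\[m_j(z)=\frac1{2\pi i}\oint_{|\zeta-1|=\kappa}\zeta^j\langle1,R_z1\rangle\,d\zeta\qquad(j=0,1),\]
where $\langle1,f\rangle=\EE_\mu f$. Then $\lambda=m_1/m_0$. Since $B1=1$, Lemma~\ref{lem:pert} gives $m_j(z)=1+O(\eta)$ and $m_j(z)-m_j(\bar z)=O(\delta)$. In particular,
\begin{equation}\label{eq:close}
\Psi(z)-\Psi(\bar z)=O(\delta n)\qquad\text{on }\cU.
\end{equation}

(ii) Let $|\zeta-1|=\kappa$, and put $R^\circ=(\zeta-ED_z)^{-1}=\sum_{j\ge0}\zeta^{-j-1}(ED_z)^j$. Two uses of the resolvent identity give
\[R_z=R^\circ+R^\circ LR^\circ,\qquad\text{where }L=B_0D_z+B_0D_zR_zB_0D_z.\]
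Since $B_0$ has a bounded kernel and $\|R_z\|=O(1)$, we have $|L|\le O(1)\Pi$. Let $\tau\ge1$ be an integer with $3k\tau\le\log n$. Define $R'$ by the same formula as $R_z$, keeping only the terms $j<\tau$ of $R^\circ$. As $\|ED_z/\zeta\|\le\sqrt\delta$ and $|E|\le B+K\Pi$,
\begin{equation}\label{eq:major}
\|R_z-R'\|=O(\delta^{\tau/2})\qquad\text{and}\qquad|R'|\le e^{O(\tau)}\Big(\Pi+\sum_{j<\tau}B^j\Big).
\end{equation}

Let $i\le3$, and for $l\in[i]$ let $a_l\in\DD_1$ be supported on a non-empty set $A_l$. For $I\subseteq[i]$, let $\rho(I)$ be the sum of $\PP(X_{t_l}\in A_l\text{ for all }l\in I)$ over all choices of distinct times $t_l\in[3k\tau]$. We claim that on $\cU$,
\begin{equation}\label{eq:der}
|\nabla_{a_1}\cdots\nabla_{a_i}\log\lambda|\le O(\delta^{\tau/2})+e^{O(\tau)}\sum_{\mathcal P}\prod_{I\in\mathcal P}\rho(I),
\end{equation}
where $\mathcal P$ ranges over the partitions of $[i]$.

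Indeed, the same derivative of $\langle1,R_z1\rangle$ is the sum, over ordered partitions $(I_1,\dots,I_j)$ of $[i]$, of
\[\langle1,R_zBD^{I_1}\cdots R_zBD^{I_j}R_z1\rangle.\]
Here $D^I$ is the derivative of $D_z$ along the $a_l$ with $l\in I$. Its entry at $e$ is at most $O(1)$ times the number of injections $\iota\colon I\to[k]$ with $e_{\iota(l)}\in A_l$ for all $l\in I$. Replace each $R_z$ by $R'$, at cost $O(\delta^{\tau/2})$, and apply the entrywise bound in~\eqref{eq:major}. Between consecutive matrices $D^I$ there is then either a power $B^{j'}$ with $1\le j'\le\tau$, which advances the process by $j'k$ steps, or a factor $\Pi$, which restarts it independently. This proves the bound~\eqref{eq:der} for the derivatives of $m_0$ and $m_1$, which are also $O(1)$. The chain rule transfers it to $\log m_1-\log m_0$.

For $i=2$, put $\sigma=|A_1||A_2|/n^2$ and $\tau=1+\lfloor2\log(1/\sigma)/\log(1/\delta)\rfloor$. Then $\delta^{\tau/2}\le\sigma$, and $e^{O(\tau)}=O(\sigma^{-0.001})$ since $\delta$ is small. By (M1) and (M4),
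\begin{equation}\label{eq:two}
|\nabla_{a_1}\nabla_{a_2}\Psi|=O(n\sigma^{0.998}).
\end{equation}
Singletons give the first bound in (ii). For the second, use~\eqref{eq:der} with the sets $\{v\},\{u\},\{u\}$ and $\tau=\lceil6\log n/\log(1/\delta)\rceil$, and sum over $u$. The error terms contribute $O(n^{-2})$. The partition with one part contributes at most $e^{O(\tau)}n^{-7/4}$, and the others at most $e^{O(\tau)}n^{-1.998}$. The total is $O(n^{-5/3})$, as required.

(iii) Write a vector $a$ coordinatewise as $a_v=\int_0^\infty(a_v/|a_v|)\one_{|a_v|>t}\,dt$. If $\|a\|_{3/2}\le1$, the support of the integrand has density at most $\min(1,t^{-3/2})$. So~\eqref{eq:two} gives $|\nabla_a\nabla_b\Psi|=O(n\|a\|_{3/2}\|b\|_{3/2})$, and the same bound holds for $\nabla_{a-\bar a}\nabla_b\Psi$.

On the other hand, $\nabla_{a-\bar a}$ annihilates $z\mapsto\Psi(\bar z)$. So on $\cU'$, Cauchy's estimate and~\eqref{eq:close} give $|\nabla_{a-\bar a}\nabla_b\Psi|=O(\delta n\|a\|_\infty\|b\|_\infty)$. Now let $\|a\|_2=\|b\|_2=1$. Split each vector into its entries of modulus at most $\delta^{-3/7}$ and the rest. The rest has $\|\cdot\|_{3/2}\le\delta^{1/7}$. Combining the two bounds gives $O(\delta^{1/7}n)$, which is (iii).
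\end{proof}

\subsection{Evaluating the integral}

\begin{proof}[Proof of Lemma~\ref{lem:cycle}(b)]
\textbf{Averaging over $Z$.}
For $w\in\DD_2$ with $\|w-\one\|_2<\eta/2$ and $y\in\DD_8$, both constant on clusters, put
\[H_{w,y}(z)=\Psi\big(w+wy(z-\bar z)\big)-\Psi(w).\]
For $z\in\DD_6$ the argument of $\Psi$ lies in $\cU'$. We check the hypotheses of Lemma~\ref{lem:nonzero}. Clearly $H_{w,y}(\one)=0$, and the Hessian has norm $O(\delta^{1/7})$ by Lemma~\ref{lem:eig}(iii).

Applying $\partial_v$ to $H_{w,y}$ amounts to applying $w_vy_v(\partial_v-\bar\partial)$ to $\Psi$, where $\bar\partial$ here denotes the average of the $\partial_u$ over the cluster of $v$. So by Lemma~\ref{lem:eig}(ii) the Hessian has entries $O(n^{-0.996})$. By Cauchy's estimate along the indicator of a cluster, a third derivative of $\Psi$ involving such an average is $O_q(n^{-1.996})$ on $\cU'$. So the sums of third derivatives are $O(n^{-2/3})$.

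Finally, $\nabla_{a-\bar a}\Psi(\one)=0$ for all $a$. Integrating (iii) and (ii) of Lemma~\ref{lem:eig} along the segment from $\one$ to $w$ shows that $g=\nabla H_{w,y}(\one)$ satisfies
\[|g|=O(\delta^{1/7}|w-\one|)\qquad\text{and}\qquad\|g\|_\infty=O(n^{-0.496}|w-\one|).\]
Lemma~\ref{lem:nonzero} now gives
\begin{equation}\label{eq:H}
\log\big|\EE e^{H_{w,y}(Z)}\big|\le O(n^{0.01})+\delta^{1/4}|w-\one|^2.
\end{equation}
If $|w-\one|\le2n^{0.2}$, it also shows that the expectation is non-zero and that the same bound holds for the absolute value of the left-hand side.

\medskip
\textbf{Localising $w$ and $y$.}
We claim that for all unimodular $w$ and all $y\in\DD_8$,
\begin{equation}\label{eq:tail}
|\Theta(w,y)|\le\exp\big(O(n^{0.01})-\Omega(n\Var(w))\big).
\end{equation}
Multiplying $w$ by a unit scalar does not change $\Theta$. So assume that the mean of $w$ is real and non-negative, which gives $\|w-\one\|_2^2\le2\Var(w)$. If $\Var(w)<\eta^2/8$, then~\eqref{eq:tail} follows from Lemma~\ref{lem:eig}(i) and~\eqref{eq:H}. Otherwise (M2) gives $\|R_w\|=O(1)$ for $|\zeta|\ge1-\eta^2/(30K)$. By Lemma~\ref{lem:pert}, no $T_z$ with $z\in\DD_{200}$ and $\bar z=w$ has an eigenvalue there. So $|\Theta(w,y)|\le e^{-\Omega(n)}$, proving~\eqref{eq:tail}.

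Let $\mathcal X$ be the space of real vectors which are constant on clusters and have sum zero. Let $\cQ$ be the cube $[-n^{0.02},n^{0.02}]^{q-1}$ in orthonormal coordinates of $\mathcal X$. The map $(\beta,\theta)\mapsto\beta e^{i\theta}$, for unit scalars $\beta$ and $\theta\in\cQ$, is injective and has constant Jacobian of order $n^{-(q-1)/2}$. Outside its image, $n\Var(w)=\Omega(n^{0.04})$. So, up to an error $\exp(-\Omega(n^{0.04}))$, the double integral in~\eqref{eq:int} equals this Jacobian times
\begin{equation}\label{eq:local}
\int\!\!\int_{\cQ}\exp\big(\Psi(e^{i\theta})+\phi(\theta,y)\big)\,d\theta\,d\nu(y),\qquad\text{where }\phi(\theta,y)=\log\EE\exp H_{e^{i\theta},y}(Z),
\end{equation}
and where $y$ ranges over real vectors with $\|y-\one\|_\infty\le n^{-0.4}$.

\medskip
\textbf{The saddle point.}
By the two-sided form of~\eqref{eq:H}, $\phi$ has a holomorphic branch on the set of $\theta\in\mathcal X+i\mathcal X$ with $|\theta|<n^{0.2}$ and complex $y$ with $\|y\|_\infty<8$. There it satisfies $|\re\phi|\le O(n^{0.01})+4\delta^{1/4}|\theta|^2$.

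Recall that if $f$ is holomorphic with $|\re f|\le A$ on a disc of radius $b$, then its $j$th Taylor coefficient at the centre has modulus at most $2Ab^{-j}$, for $j\ge1$. Let $\phi_j$ be the homogeneous parts of $\phi(\cdot,\one)$. The radius $n^{0.005}$ gives $\phi_1(\theta)=O(n^{0.005}|\theta|)$. The radius $n^{0.2}$ gives $|\phi_2(\theta)|\le9\delta^{1/4}|\theta|^2$, and also $\sum_{j\ge3}\phi_j(\theta)=o(1)$ when $|\theta|=O_q(n^{0.02})$. For such $\theta$ and for $y$ as in~\eqref{eq:local}, the same fact applied in the variable $y$ gives $\phi(\theta,y)-\phi(\theta,\one)=O_q(n^{0.04-0.4})=o(1)$.

The function $\Psi(e^{i\theta})$ is holomorphic and $O(n)$ on a ball of radius $\Omega_q(\sqrt n)$. By Lemma~\ref{lem:eig}(i), it has no constant or linear term, and on $\mathcal X$ its quadratic term has real part at most $-|\theta|^2/(3kK)$. Hence, uniformly for complex $|\theta|=O_q(n^{0.02})$, the exponent in~\eqref{eq:local} equals
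\[\phi_0+\phi_1(\theta)-Q(\theta)+o(1).\]
Here $Q$ is a complex quadratic form, independent of $y$, with coefficients $O_q(1)$ and with $\re Q(\theta)\ge|\theta|^2/(4kK)$ on $\mathcal X$. In particular its matrix has a bounded inverse. Completing the square gives $\phi_1(\theta)-Q(\theta)=Q(\theta^*)-Q(\theta-\theta^*)$ for a complex $\theta^*$ with $|\theta^*|=O(n^{0.005})$.

On $\partial\cQ+[0,1]\theta^*$ the integrand has modulus at most $\exp(-\Omega(n^{0.04}))$. By Cauchy's theorem we may replace $\cQ$ by $\cQ+\theta^*$ with an error of that size. Since $\re\phi_0$ and $Q(\theta^*)$ are $O_q(n^{0.01})$, this error is negligible, and the inner integral is
\[(1+o(1))\,e^{\phi_0+Q(\theta^*)}\,\pi^{(q-1)/2}(\det Q)^{-1/2}.\]
This holds uniformly in $y$, and the main term does not depend on $y$. So~\eqref{eq:local} has modulus at least $\exp(-O_q(n^{0.01}))$, which dominates all the errors above. As $\ham(M)\ge0$, the result follows from~\eqref{eq:int}.
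\end{proof}

\section{Proof of the Non-vanishing Lemma}\label{sec:nonzero}

All constants in this section are absolute.

\subsection{Reduction to multilinear functions}

The function $H^\flat(z)=\EE H(zZ)$ consists of the squarefree monomials of $H$. So $e^H$ and $e^{H^\flat}$ have the same squarefree monomials, and $\EE e^{H(Z)}=\EE e^{H^\flat(Z)}$ by~\eqref{eq:Z}. Replacing the coordinates of $\one$ by those of $Z$ one at a time shows that
\[|\EE f(Z)-f(\one)|\le5\sum_u\sup_{\DD_2}|\partial_u^2f|\]
for holomorphic $f$. Taking $f=H$ gives $H^\flat(\one)=O(n^{0.005})$. Taking $f=z_v\partial_vH$ gives $\partial_vH^\flat(\one)=g_v+O(n^{-1/2})$.

We may therefore replace $H$ by $H^\flat-H^\flat(\one)$. Write $h=\nabla H$. Now $H$ is multilinear, $H(\one)=0$ and $|h(\one)|^2=O(N)$. On $\DD_3$ the Hessian has norm at most $4\delta_0$ and entries at most $4n^{-0.995}$. So there $h$ is $4\delta_0$-Lipschitz and each $h_v$ is $4n^{-0.495}$-Lipschitz. For the lower bound we may also assume $N\le2\sqrt n$ and $\|h(\one)\|_\infty\le\frac1{10}$.

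\subsection{The upper bound}

The function $-\log(1+\cos\vartheta)$ has second derivative at least $\frac12$. By the contraction theorem~\cite{Caf}, $\vartheta$ is a $\sqrt2$-Lipschitz function of a standard Gaussian variable. The Gaussian inequality $\EE e^{f-\EE f}\le\EE\exp(\frac{\pi^2}8|\nabla f|^2)$ of Maurey and Pisier~\cite{Pis} thus gives
\begin{equation}\label{eq:MP}
\EE e^{f(Z)-\EE f(Z)}\le\EE e^{10|\nabla f(Z)|^2}
\end{equation}
for smooth real $f$. In particular, a real $L$-Lipschitz function of $Z$ deviates from its mean by $t$ with probability at most $2\exp(-t^2/(40L^2))$.

By multilinearity, $\EE H(Z)=0$ and $\EE h(Z)=h(\one)$. Each $h_v(Z)$ has variance $O(n^{-0.99})$, so $\EE|h(Z)|^2=O(N)$. Since $|h|$ is $4\delta_0$-Lipschitz, we obtain the first of the following bounds, for any constant $A$ and any $\delta_0$ small in terms of $A$:
\begin{equation}\label{eq:mom}
\EE e^{A|h(Z)|^2}\le e^{O(N)},\qquad\EE e^{A|H(Z)|}\le e^{O(N)}.
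\end{equation}
The second follows from the first by applying~\eqref{eq:MP} to multiples of the real and imaginary parts of $H$. This proves the upper bound. We use~\eqref{eq:mom} only for finitely many absolute constants $A$.

\subsection{The dynamics}

Let $\chi$ be the nearest-point projection of $\CC$ onto the disc $|\zeta|\le\frac13$. A \emph{random update} chooses a uniform $v\in V$ and an independent copy $Z'$ of $Z_v$, and replaces the coordinate $z_v$ of $z$ by
\[\frac{Z'}{1+\chi(h_v(z))}.\]
It maps $\DD_3$ to itself, and the new coordinate is a $\frac92$-Lipschitz function of $h_v(z)$. Let $\Phi_t$ be the composition of the first $t$ of a sequence of independent updates, independent of $Z$. Put $t_0=\lceil n^{1.6}\rceil$.

\begin{claim}\label{cl:dyn}
Let $z^0$ be $Z$, or $Z$ with one given coordinate replaced by a given number of modulus at most $3$. For $t\le t_0$, the point $z^t=\Phi_tz^0$ satisfies
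\[\EE e^{4|H(z^t)|}\le e^{O(N)}\qquad\text{and}\qquad\PP\big(\|h(z^t)\|_\infty>\tfrac14\big)\le\exp(-n^{0.9}).\]
\end{claim}

\begin{proof}
Let $\hat Z^0=Z$, and obtain $\hat Z^t$ by setting the chosen coordinate to $Z'$ at each update. Then $\hat Z^t$ has the distribution of $Z$. Put $W_t=|z^t-\hat Z^t|^2$.

An update at $v$ removes from $W_t$ a term $s'=|z^t_v-\hat Z^t_v|^2\le25$, and adds a term $s\le\min(1,9|h_v(z^t)|^2)$. By convexity, $e^{12(s-s')}\le1+e^{12}s-s'/30$. Also $|h(z^t)|^2\le2|h(\hat Z^t)|^2+32\delta_0^2W_t$. Averaging over $v$, with $A=18e^{12}$, gives
\[\EE\big[e^{12W_{t+1}}-e^{12W_t}\,\big|\,z^t,\hat Z^t\big]\le\frac{e^{12W_t}}n\Big(A|h(\hat Z^t)|^2-\frac{W_t}{40}\Big)\le\exp\big(481A|h(\hat Z^t)|^2\big).\]
The last step holds because the bracket is negative unless $W_t\le40A|h(\hat Z^t)|^2$. Summing over $t$ and using~\eqref{eq:mom}, we get $\EE e^{12W_t}\le e^{O(N)}$ for $t\le t_0$.

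By Taylor's theorem, $|H(z^t)|\le|H(\hat Z^t)|+|h(\hat Z^t)|^2+W_t$. H\"older's inequality gives the first assertion. For the second, use
\[|h_v(z^t)|\le\tfrac1{10}+|h_v(\hat Z^t)-h_v(\one)|+4n^{-0.495}\sqrt{W_t}.\]
Each of the last two terms exceeds $\frac1{20}$ with probability at most $\exp(-\Omega(n^{0.99}))$.
\end{proof}

\subsection{The lower bound}

Put $\Lambda_t=\EE\exp\big(H(Z)-H(\Phi_tZ)\big)$, so that $\Lambda_0=1$. We first show that $\Lambda_t$ hardly changes with $t$.

Fix $v$ and all coordinates of $Z$ except $Z_v$. Then $H=H_0+h_vZ_v$ with $H_0$ and $h_v$ fixed. Suppose that $|h_v|\le\frac13$, and that $f$ is holomorphic near the disc $|\zeta|\le3$. By~\eqref{eq:Z},
\begin{equation}\label{eq:inv}
\EE\big[e^{H}f(Z_v)\big]=e^{H_0}\big((1+h_v)f(0)+f'(0)\big)=\EE\Big[e^{H}f\Big(\frac{Z'}{1+h_v}\Big)\Big].
\end{equation}

For $t<t_0$, regard $\Phi_{t+1}$ as one update, at a vertex $v$, followed by an independent copy of $\Phi_t$. Let $Z^\zeta$ be $Z$ with coordinate $v$ replaced by $\zeta$. Let $\mathcal E$ be the event that $\|h(\Phi_jZ^\zeta)\|_\infty<\frac13$ for all $0\le j\le t$ and all $|\zeta|\le3$. It depends neither on $Z_v$ nor on the variable $Z'$ of the first update.

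Each update multiplies $\ell_1$-distances by at most $1+18n^{-0.995}$. So $h(\Phi_jZ^\zeta)$ is an $\exp(O(n^{0.605}))$-Lipschitz function of $\zeta$. Applying Claim~\ref{cl:dyn} to all $\zeta$ in a net of mesh $\exp(-n^{0.7})$ gives $\PP(\mathcal E^c)\le\exp(-n^{0.8})$.

On $\mathcal E$, the projection $\chi$ acts as the identity along all these trajectories. So $f(\zeta)=\exp(-H(\Phi_tZ^\zeta))$ extends holomorphically to a neighbourhood of the disc $|\zeta|\le3$. By~\eqref{eq:inv}, the event $\mathcal E$ contributes equally to $\Lambda_t$ and $\Lambda_{t+1}$. H\"older's inequality and Claim~\ref{cl:dyn} give $|\Lambda_{t+1}-\Lambda_t|\le e^{O(N)}\PP(\mathcal E^c)^{1/2}$. Since $N\le2\sqrt n$, it follows that $\Lambda_{t_0}=1+o(1)$.

Next we show that the dynamics forgets its starting point. Applying the same update to $z$ and $z'$ multiplies $|z-z'|^2$ in expectation by at most $1-(1-324\delta_0^2)/n\le1-1/(2n)$. So if $\tilde Z$ is an independent copy of $Z$, then
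\[\EE|\Phi_{t_0}Z-\Phi_{t_0}\tilde Z|^2\le16n\exp(-n^{0.6}/2).\]
On $\DD_3$ we have $|h|\le n$, and therefore $|e^{-H(z)}-e^{-H(z')}|\le n|z-z'|(e^{|H(z)|}+e^{|H(z')|})$. By H\"older's inequality and Claim~\ref{cl:dyn}, replacing $\Phi_{t_0}Z$ by $\Phi_{t_0}\tilde Z$ changes $\Lambda_{t_0}$ by $o(1)$. Independence now gives
\[\EE e^{H(Z)}\cdot\EE e^{-H(\Phi_{t_0}\tilde Z)}=1+o(1).\]
The second factor has modulus at most $e^{O(N)}$ by Claim~\ref{cl:dyn}. Hence $|\EE e^{H(Z)}|\ge e^{-O(N)}$, which proves Lemma~\ref{lem:nonzero}.\qed

\appendix
\section{Links and dense models}

\begin{proof}[Proof of Lemma~\ref{lem:link}]
We use a lemma of Bilu and Linial~\cite[Lemma~3.3]{BL}. Suppose that a real symmetric matrix $L$ has zero diagonal and rows of $\ell_1$-norm at most $D$, and that $|\one_X^TL\one_Y|\le a\sqrt{|X||Y|}$ for all disjoint $X,Y$, where $a\le D$. Then $\|L\|=O(a(1+\log(D/a)))$.

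Let $\sigma>0$ be small. We claim that a.a.s., in every link, all disjoint $X,Y$ with $|X|\le|Y|=m$ satisfy $\big|e(X,Y)-p|X||Y|\big|\le\sigma^2dm$. For each $m$ there are at most $(en/m)^{2m}$ pairs in a link. If $m\ge\sigma^4n/9$, a pair fails with probability at most $2\exp(-\sigma^4dm/3)$ by Chernoff's bound. Otherwise only the upper tail matters, and it has probability at most $(em/(\sigma^2n))^{\sigma^2dm}\le(m/n)^{\sigma^2dm/2}$. For large $d$ the total failure probability is $o(n^{-k})$ per link, which proves the claim.

Now let $X$ and $Y$ consist of vertices of degree at most $2d$. Then $\big|e(X,Y)-p|X||Y|\big|\le2\sigma d\sqrt{|X||Y|}$. This follows from the claim if $|X|\ge\sigma^2|Y|$, and otherwise holds because both terms are at most $2d|X|$. Applying the quoted lemma to $A-p(J-I)$, with $D=3d$, gives $\|A-pJ\|\le1+O(\sigma\log(1/\sigma))d\le\xi d$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dense}]
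Let $X$ range over real matrices of trace norm at most $1$, and let $X_+$ be the entrywise positive part of $X$. By the minimax theorem,
\[\min_{0\le U\le J}\|W-pU\|=\max_X\big(\langle W,X\rangle-p\langle J,X_+\rangle\big)\le\max_X\langle A-pJ,X_+\rangle.\]
We can write $X_{ab}=s_at_b\langle x_a,y_b\rangle$, with unit vectors $x_a,y_b$ and non-negative vectors $s,t$ of Euclidean norm at most $1$. Taking tensor powers of the unit vectors shows that $(s_at_b\langle x_a,y_b\rangle^j)$ has trace norm at most $1$ for every $j\ge0$. Choose a polynomial $\sum_jc_ju^j$ which is within $\sigma/6$ of $\max(u,0)$ on $[-1,1]$. Then
\[\langle A-pJ,X_+\rangle\le\xi d\sum_j|c_j|+\frac\sigma6\|A+pJ\|\le\sigma d\]
if $\xi$ is small enough.
\end{proof}

\end{document}
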